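\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Sp{\mathbb S}
\def\loc{{\rm loc}}
\def\wt{\widetilde}

\title[Sobolev homeomorphisms in odd dimension]
{On the approximation of Sobolev homeomorphisms\\ in odd dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a positive answer to the Ball--Evans approximation problem in every odd dimension $n=2k+1\geq 5$, for the exponents $k<p<k+1$ and under a purely topological assumption, which always holds on contractible domains. In particular, every $W^{1,p}$ homeomorphism defined on a cube is a strong $W^{1,p}$ limit of diffeomorphisms, and also of piecewise affine homeomorphisms. This is known to be false for every $p<k$. To our knowledge, no positive answer was known for any exponent in any dimension larger than three.
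\end{abstract}

\maketitle

\section{Introduction}

This paper deals with Sobolev homeomorphisms $f:\Omega\to\Delta$ between two domains, that is, connected open sets, of $\R^n$. Convolution approximates such a map by smooth ones, but it destroys injectivity. In nonlinear elasticity injectivity expresses the non-interpenetration of matter, so the regularized maps are no longer admissible deformations. This led Ball~\cite{Ball}, who attributes the problem to Evans, to ask the following.

\smallskip\noindent
{\bf Question.} Is every homeomorphism $f\in W^{1,p}(\Omega;\R^n)$ a limit in $W^{1,p}$ of diffeomorphisms, or of piecewise affine homeomorphisms?
\smallskip

In the plane the answer is positive, by Iwaniec, Kovalev and Onninen~\cite{IKO} for $p>1$ and by Hencl and Pratelli~\cite{HP} for $p=1$. Two recent preprints~\cite{O1,O2} give a positive answer for $n=3$ and every finite $p$. For $n\geq 4$, instead, the known general results are negative. Following Hencl and Vejnar~\cite{HV}, Campbell, Hencl and Tengvall~\cite{CHT} constructed, for every $p<\lfloor n/2\rfloor$, a homeomorphism defined on a cube which cannot be approximated even in $W^{1,p}_\loc$, because its Jacobian changes sign. On the positive side, maps which are already piecewise affine can be smoothed when $n=4$, see~\cite{CDV}. Hencl's survey~\cite[Open problems~1 and~3]{H} asks for a positive result for any value of $p$, and asks whether counterexamples persist beyond $\lfloor n/2\rfloor$. We show that in odd dimension, on a cube, there are none in the whole next interval of exponents.

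\begin{thmA}[Approximation in odd dimension]
Let $n=2k+1\geq5$ and $k<p<k+1$, and let $f:\Omega\to\Delta$ be a homeomorphism of class $W^{1,p}_\loc$ between domains of $\R^n$.
\begin{enumerate}
\item[(i)] If $\Omega$ is contractible, then $f$ is a limit in $W^{1,p}_\loc(\Omega)$ of smooth diffeomorphisms of $\Omega$ onto $\Delta$.
\item[(ii)] For arbitrary $\Omega$, if $f$ is a locally uniform limit of smooth embeddings $\Omega\to\R^n$, then it is also a limit of smooth embeddings in $W^{1,p}_\loc(\Omega)$. The assumption always holds if $n\in\{5,7\}$ and $H^3(\Omega;\Z_2)=0$.
\item[(iii)] In both cases, if $\Omega$ is bounded and Lipschitz and $f\in W^{1,p}(\Omega)$, then $f$ is a limit in $W^{1,p}(\Omega)$ of smooth embeddings, and also of finitely piecewise affine homeomorphisms, defined on neighbourhoods of $\overline\Omega$.
\end{enumerate}
\end{thmA}

A smooth embedding of $\Omega$ means a $C^\infty$ diffeomorphism onto an open set. Nothing is assumed about $f^{-1}$, and the Jacobian of $f$ may vanish on a set of positive measure. By~\cite{CHT}, the lower bound $k$ cannot be replaced by a smaller number. We do not treat even dimensions or the remaining exponents. Nor do we claim uniform convergence, or that the maps in~(iii) send $\Omega$ onto $\Delta$.

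Let us describe the argument and its debts. Since $p<k+1$, the energy of a diffeomorphism can be bounded, after a reparametrization, by its energy on the $k$-skeleton of a grid. This is the homogeneous extension used for Sobolev maps into manifolds~\cite{Be,HL}. Strong convergence requires more. As in~\cite{DP,HP,P}, the approximating map has to be affine on most small cubes, while an energy bound suffices on the others. Where $Df$ is singular we take these cubes inside slices transversal to its kernel, and we compress the kernel directions at the end. Radial collapse of cells and compression of the kernel are both used in dimension three in~\cite{O1}, although we need no result from that paper.

The main point is then to find one diffeomorphism which has prescribed affine values on the cubes and is Sobolev-close to a given map on the $k$-skeleton. The relevance of this skeleton is already visible in the linking argument of Hencl and Mal\'y~\cite{HM}. For $k\geq 2$, embeddings of a $k$-complex in $\R^{2k+1}$ are classified by a single cohomology class; this is Wu's theorem~\cite{Wu}, based on the method of van Kampen and Shapiro, see~\cite[Section~4]{Sk}. Our Proposition~\ref{main} is a version of it with control of the Sobolev norm, relative to cubes whose dimension can be as large as $n$. Each cube may create an additional obstruction in $\Z_2$, which we remove by turning the cube once around itself.

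Section~\ref{prelim} collects the known facts that we use. Section~\ref{top} contains the topological construction, and Theorem~A is proved in Section~\ref{approx}.

\section{Preliminaries and known results\label{prelim}}

From now on $n=2k+1$, $k\geq2$ and $k<p<k+1$, and $C$ denotes constants depending only on $n$ and $p$. A \emph{cell complex} is a finite regular CW complex in $\R^n$ whose closed cells are convex polytopes; a face of such a polytope may be subdivided into several cells. Cells are closed, $\mathring\sigma$ is the relative interior of $\sigma$, and $D_\sigma$ is the derivative tangential to $\sigma$. We use freely general position, the isotopy extension theorem and the disc theorem, for which see~\cite{Hi}. We start with two results on homeomorphisms.

\begin{theorem}[\cite{HM}]\label{sign}
A sense-preserving homeomorphism of class $W^{1,p}_\loc$ with $p>\lfloor n/2\rfloor$ satisfies $\det Df\geq0$ almost everywhere.
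\end{theorem}

\begin{theorem}[{\cite[Essay~I, Theorem~4.1, and Essay~IV, Theorem~10.1]{KS}}]\label{ks}
Let $n\geq5$, and assume that every map from $\Omega$ to the space $TOP/O$ is null-homotopic. Then every homeomorphism $\Omega\to\Delta$ is a locally uniform limit of diffeomorphisms $\Omega\to\Delta$.
\end{theorem}

The assumption holds if $\Omega$ is contractible. It also holds if $n\leq7$ and $H^3(\Omega;\Z_2)=0$. Indeed, $\Omega$ then has the homotopy type of a complex of dimension at most $6$, and in these degrees the only nonzero homotopy group of $TOP/O$ is $\pi_3=\Z_2$, see~\cite[Essay~V]{KS}.

Given a homotopy $W_t$, the \emph{crossing number} of two oriented $k$-cells is the algebraic intersection number of their traces $(x,t)\mapsto(W_t(x),t)$ in $\R^n\times[0,1]$. The following fact is classical.

\begin{lemma}\label{whitney}
Let $M\subseteq\R^n$ be a simply connected domain, and $N$ a finite disjoint union of open $k$-cells. Let $W_t:N\to M$ be a homotopy between two proper smooth embeddings, stationary outside a compact set. If any two distinct cells have crossing number zero, then $W_1=\Psi\circ W_0$ for a compactly supported diffeomorphism $\Psi$ of $M$.
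\end{lemma}
\begin{proof}
In general position the trace is an immersion of a $(k+1)$-manifold into the simply connected $(2k+2)$-manifold $M\times[0,1]$, with finitely many double points. Adding local kinks, we can make the self-intersection number of each component vanish as well. Since $k+1\geq3$, the Whitney trick~\cite{Wh} removes all the double points. We obtain a concordance which is a product outside a compact set.

Hudson's theorem~\cite{Hu} says that, in codimension at least $3$, two smooth embeddings of a compact manifold which are concordant relative to the boundary are ambient isotopic relative to the boundary. We apply it in a large compact smooth subdomain of $M$ whose boundary is transversal to $W_0(N)$.
\end{proof}

We conclude with two analytic lemmas, the first of which uses $p<k+1$ and the second $p>k$.

\begin{lemma}[Radial collapse]\label{radial}
Let $\sigma\subset\Omega$ be a convex polytope of dimension $j>k$, let $O\subseteq\Omega$ be an open set containing $\mathring\sigma$, let $G:\Omega\to\R^n$ be smooth, and let $\eta>0$. There is a diffeomorphism $\phi$, compactly supported in $O$, such that
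\[
\fint_\sigma|D_\sigma(G\circ\phi)|^p\leq C_\sigma\fint_{\partial\sigma}|D_{\partial\sigma}G|^p+\eta\,,
\]
where $C_\sigma$ depends only on $p$ and on $\sigma$ up to similarities.
\end{lemma}
\begin{proof}
Assume $0\in\mathring\sigma\subset\R^j$, and let $\mu$ be the gauge of $\sigma$. For small $s>0$ set $\phi_s(x)=x/\max\{\mu(x),s\}$ on $\sigma$. In polar coordinates, the contribution of $\{\mu>s\}$ to the mean of $|D_\sigma(G\circ\phi_s)|^p$ is bounded by the boundary term above, because $\int_0^1t^{j-1-p}\,dt<\infty$. The contribution of $\{\mu\leq s\}$ is $s^{j-p}\fint_\sigma|D_\sigma G|^p$, which is less than $\eta/2$ for small $s$.

Now approximate $\phi_s$ by maps $x\mapsto\vartheta_l(\mu_l(x))\,x/\mu_l(x)$. Here $\mu_l$ are the gauges of smooth convex bodies exhausting $\mathring\sigma$, and $\vartheta_l$ are diffeomorphisms of $[0,\infty)$, linear near $0$, equal to the identity on $[1,\infty)$, and tending to $\min\{t/s,1\}$ on $[0,1]$. They can be chosen so that the derivatives of these maps are bounded and converge almost everywhere; hence the energies converge. Each of the maps is compactly supported in $\mathring\sigma$, and is isotopic to the identity by linear interpolation of $\vartheta_l$. Running the isotopy in the normal directions extends it to the required $\phi$.
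\end{proof}

\begin{lemma}\label{cover}
If $c$ is a $k$-cube of side $h$ and $v\in W^{1,p}(c;\R^n)$, then $v(c)$ is covered by at most $C(1+\fint_c|D_cv|^p)$ sets of diameter at most $h$.
\end{lemma}
\begin{proof}
By scaling, $h=1$. Subdivide $c$ dyadically, stopping as soon as the oscillation of $v$ on a cube is at most $1$. By Morrey's inequality, a cube of side $2^{-j}$ on which we do not stop carries energy at least $2^{j(p-k)}/C$. So the total number of such cubes is at most $C\sum_j2^{-j(p-k)}\int_c|D_cv|^p$, and each of them has $2^k$ children.
\end{proof}

\section{Almost embeddings of the middle skeleton\label{top}}

Let $P\subset\Omega$ be a cell complex, and let $K$ be its $k$-skeleton. We assume that finitely many pairwise disjoint cubes $q^+$, of possibly different dimensions between $k+1$ and $n$, are given, with the following properties. Each $q^+$ is a subcomplex whose cells form a regular cubical grid with at least four cubes per side. Every cell of $K$ which meets the relative interior of $q^+$ is contained in $q^+$. Removing the outer layer of cubes from $q^+$ leaves a cube $q$, which we call a \emph{core}. We let $S$ be the union of the cores, $S_s$ its closed $s$-neighbourhood in $\R^n$, and
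\[
X=K\cup S\,.
\]
A continuous map on a complex is an \emph{almost embedding} if disjoint cells have disjoint images. The goal of this section is the following result.

\begin{prop}\label{main}
Let $V\subseteq\R^n$ be open and contractible, let $G_0:\Omega\to V$ be an orientation-preserving smooth embedding, and let $u:X\to V$ be continuous and of class $W^{1,p}$ on each cell of $K$. Assume that
\begin{enumerate}
\item[(a)] for every core $q$, the map $u$ agrees on $X\cap q^+$ with an affine map $a_q$ of $\R^n$ with positive determinant, and $u(X\setminus q)\cap u(q)=\emptyset$;
\item[(b)] $u|_K$ and $G_0|_K$ are homotopic through almost embeddings $K\to\R^n$.
\end{enumerate}
Then for every $\eta>0$ there is a compactly supported diffeomorphism $\Psi$ of $V$ such that $G=\Psi\circ G_0$ equals $u$ on $S$, and $\|G-u\|_{W^{1,p}(\sigma)}<\eta$ for every cell $\sigma$ of $K$.
\end{prop}

On a vertex, the norm is the absolute value. Notice that $u$ is an almost embedding of the whole of $X$, by~(a) and~(b).

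The \emph{deleted product} $\wt X$ is the union of the cells $\sigma\times\tau$ of $X\times X$ with $\sigma\cap\tau=\emptyset$, and similarly for subcomplexes. Let $Y\subseteq\wt X$ be the union of those cells which have a factor in $S$. The involution $T(x,y)=(y,x)$ acts freely on $\wt X$, and an almost embedding $v$ has the equivariant Gauss map
\[
\gamma_v:\wt X\to\Sp^{2k}\,,\qquad\gamma_v(x,y)=\frac{v(x)-v(y)}{|v(x)-v(y)|}\,.
\]
We write $H_T^*$ for the cohomology of equivariant cellular cochains with values in $\pi_{2k}(\Sp^{2k})=\Z$, on which the antipodal map acts by $-1$. We need two standard facts of obstruction theory~\cite[Section~II.3]{tD}, for a pair $(E,E')$ of complexes with a free involution.

First, two equivariant maps $\gamma,\gamma':E\to\Sp^{2k}$ and an equivariant homotopy $\Gamma$ between their restrictions to $E'$ have a difference class $o(\gamma,\gamma';\Gamma)\in H_T^{2k}(E,E')$. After extending $\Gamma$ to the $(2k-1)$-skeleton, its value on a $2k$-cell $e$ is the degree of the resulting map on $\partial(e\times[0,1])$. This class is natural, it is additive under concatenation, and it vanishes if $\Gamma$ extends to $E$.

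Second, two such homotopies have in the same way a natural difference class $\beta(\Gamma,\Gamma')\in H_T^{2k-1}(E')$, and
\begin{equation}\label{change}
o(\gamma,\gamma';\Gamma')-o(\gamma,\gamma';\Gamma)=\pm\,\delta\beta(\Gamma,\Gamma')\,.
\end{equation}

\begin{lemma}\label{cohom}
The restriction maps
\[
H_T^{2k}(\wt X)\to H_T^{2k}(\wt K)\,,\qquad
H_T^{2k-1}(Y)\to\bigoplus\nolimits_qH_T^{2k-1}(\wt q\,)
\]
are injective. If $q$ has dimension $r$, then $\gamma_u$ is a homotopy equivalence from $\wt q$ onto the sphere $\Sp^{r-1}$ of the directions of $u(q)$. The group $H_T^{2k-1}(\wt q\,)$ vanishes if $r<2k$; otherwise it is $\Z_2$, generated by the class which has value $1$ on a hemisphere of $\Sp^{2k-1}\subseteq\Sp^{r-1}$.
\end{lemma}
\begin{proof}
\emph{The first map.} For a cell $\alpha\subseteq S$, let $K_\alpha$ be the union of the cells of $K$ disjoint from $\alpha$. We claim that, in ordinary cohomology,
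\begin{equation}\label{local}
H^j(K,K_\alpha)=0\ \hbox{ for }j<k\,,\qquad H^k(K,K_\alpha)\to H^k(K)\ \hbox{ is injective}.
\end{equation}
Indeed, if $\alpha\subseteq q$ then $(K,K_\alpha)$ is the $k$-skeleton of the pair $(K\cup q^+,(K\cup q^+)\setminus B)$, where $B$ is an open box of dimension $r>k$ around $\alpha$. The cohomology of this pair vanishes in all degrees up to $k$. Hence $H^j(K)\to H^j(K_\alpha)$ is an isomorphism for $j<k$, which gives~\eqref{local}.

A cell of $X\times X$ of dimension at most $2k+1$ has at most one factor outside $K$. So a class in the kernel of the first map is represented by the equivariant symmetrization of an ordinary $2k$-cocycle $z$ on $\wt X$ which vanishes on the cells of $K\times X$. It is enough to show that $z$ is a coboundary.

Extend $z$ by zero to $X\times X$. We correct it, only on cells outside $\wt X$, by induction on $\dim\alpha=k+1,\dots,2k+1$, so as to annihilate the cochains
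\[
y_\alpha(\tau)=\delta z(\alpha\times\tau)\,,\qquad\tau\subseteq K,\quad\dim\tau=2k+1-\dim\alpha\,.
\]
Each $y_\alpha$ vanishes on $K_\alpha$. If $\dim\alpha=k+1$, then $y_\alpha=\pm\delta\big(z(\alpha\times\cdot\,)\big)$ is a coboundary in $K$. If $\dim\alpha>k+1$, then $y_\alpha$ has degree less than $k$, and it is a cocycle because $\delta\delta z=0$ and the faces of $\alpha$ have already been treated. In both cases~\eqref{local} shows that $y_\alpha$ is a coboundary relative to $K_\alpha$ (so it is zero if its degree is zero). Adding a primitive, with the right sign, to $z(\alpha\times\cdot\,)$ gives $y_\alpha=0$.

In the end $z$ is a cocycle on $X\times X$ which vanishes on $K\times K$. Collapsing each core to a point shows that $X$ has the homotopy type of a $k$-complex, so the identity of $X$ is homotopic to a map into $K$. Therefore $z$ is a coboundary.

\emph{The second map.} The equivariant cochains of $(Y,\wt S)$ are the ordinary cochains on the cells $\alpha\times\tau$, where $\tau\not\subseteq S$ and $\alpha$ belongs to the subcomplex $S^\tau$ of the cells of $S$ disjoint from $\tau$. Each component of $S^\tau$ is a core, possibly with an open box around a boundary cell removed, hence it is contractible. Filtering by $\dim\tau\leq k$, we get $H_T^j(Y,\wt S)=0$ for $j>k$, in particular for $j=2k-1$. Injectivity follows, since the components of $\wt S$ other than the $\wt q$ are products of two cubes, exchanged in pairs by $T$.

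\emph{The sphere.} Identify $q$ with $[0,\ell]^r$ and its unit grid. Then $\wt q$ is covered by the subcomplexes
\[
E_i^+=\big\{(x,y):\ y_i\leq j<j+1\leq x_i\ \hbox{ for some }j\in\Z\big\}\,,\qquad E_i^-=T(E_i^+)\,.
\]
The direction of $x-y$ sends $E_i^\pm$ into the open hemisphere $\{\pm v_i>0\}$. Corresponding intersections of the two covers are both empty or both contractible, so we have a homotopy equivalence. Finally, for the decomposition of $\Sp^{r-1}$ into hemispheres the equivariant cochain complex is $\Z\xrightarrow{2}\Z\xrightarrow{0}\Z\xrightarrow{2}\cdots$, in degrees $0,\dots,r-1$. This gives the last assertion.
\end{proof}

Let $a$ be the map which equals $a_q$ near each core $q$. By~(a), for all small $s$ it embeds $S_s$ in $V$, and
\begin{equation}\label{margin}
u=a\ \hbox{ on }X\cap S_s\,,\qquad u(X\setminus S_s)\cap a(S_s)=\emptyset\,.
\end{equation}
We call $G$ \emph{adapted} if it is obtained from $G_0$ by a compactly supported smooth isotopy of $V$, and $G=a$ near $S$. Adapted maps exist by the disc theorem. A homotopy on $X$ is \emph{admissible} if it is stationary and equal to $a$ near $S$, and it keeps $X\setminus S$ in $V\setminus a(S)$.

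The complement in $V$ of finitely many disjoint compact convex sets is $(n-2)$-connected, and $n-2\geq k+1$. Hence every adapted $G$ is joined to $u$ by an admissible homotopy, which is unique up to admissible deformations. It induces a homotopy $\Gamma$ of Gauss maps on $Y$, so we have a well defined class
\[
o(G)=o(\gamma_G,\gamma_u;\Gamma)\in H_T^{2k}(\wt X,Y)\,.
\]
By additivity, it does not change under isotopies of $V$ which are fixed near $a(S)$.

\begin{lemma}\label{turn}
There is an adapted $G$ with $o(G)=0$.
\end{lemma}
\begin{proof}
Take any adapted $G$, and let $\Gamma$ be as above. By~(b), the image of $o(G)$ in $H_T^{2k}(\wt K)$ is zero. By Lemma~\ref{cohom}, so is its image in $H_T^{2k}(\wt X)$. Thus $o(G)=\delta\beta$ for some $\beta\in H_T^{2k-1}(Y)$, and $2\beta=0$ by the same lemma.

For each core $q$ with $\beta|_{\wt q}\neq0$ we move a small convex neighbourhood of $a(q)$ as follows: we shrink it homothetically to a tiny size, rotate it through a full turn, and expand it back. The axis of the rotation is the $(n-2)$-dimensional space spanned by the boundary of the hemisphere in Lemma~\ref{cohom}. These motions extend to an isotopy of $V$, which can be taken fixed near the other sets $a(q)$. It carries $G$ to another adapted map $G'$.

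Let $\Gamma'$ be the homotopy on $Y$ induced by this isotopy followed by an admissible homotopy from $G'$ to $u$. Its first part extends to $\wt X$, so $o(G')=o(\gamma_G,\gamma_u;\Gamma')$. During the rotation the hemisphere keeps its boundary fixed and sweeps $\Sp^{2k}$ exactly once. So $\beta(\Gamma,\Gamma')$ restricts to the generator on $\wt q$ for the cores that we have turned, and to zero for the others. By Lemma~\ref{cohom} it equals $\beta$, and~\eqref{change} gives $o(G')=\delta\beta\pm\delta\beta=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{main}]
Fix $s_0$ so small that~\eqref{margin} holds for $s\leq s_0$, and that the map of Lemma~\ref{turn} equals $a$ on $S_{s_0}$. Set $s_j=4^{-j}s_0$, and let $K^j$ be the $j$-skeleton. For $0\leq j\leq k$ consider the following statement, which is true for $j=0$.
\begin{enumerate}
\item[$(*_j)$] There are adapted maps $G$, with $o(G)=0$ and $G=a$ on $S_{s_j}$, which are arbitrarily close to $u$ in $W^{1,p}$ on all cells of dimension less than $j$.
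\end{enumerate}

\emph{Step I. Smoothing $u$ on the $j$-cells.} Let $G$ be as in $(*_j)$, and let $\sigma\not\subseteq S$ be a $j$-cell. The conical (one-homogeneous) extension $v$ of $(G-u)|_{\partial\sigma}$ is small in $W^{1,p}(\sigma)$, and $u+v-G\in W_0^{1,p}(\sigma)$. Hence there is a map $w\in G+C_c^\infty(\mathring\sigma)$ close to $u$ in $W^{1,p}(\sigma)$; for $j=0$ simply take $w=u$. Since $u=G$ on $X\cap S_{s_j}$, a fixed cut-off lets us also assume that $w=G$ on $\sigma\cap S_{2s_{j+1}}$.

By Morrey's inequality $w$ is uniformly close to $u$. So by~\eqref{margin} it sends the points outside $S_{s_{j+1}}$ to points outside $a(S_{s_{j+1}})$. Since $2j<n$, after a small perturbation $w$ is an embedding of $K^j\cup S$, which is a smooth embedding on each cell and still equals $G$ near $K^{j-1}$ and in $S_{2s_{j+1}}$.

\emph{Step II. The cells of dimension $j<k$.} Since $V\setminus a(S_{s_{j+1}})$ is $(n-2)$-connected, there is a homotopy from $G$ to $w$ on $K^j$ which is stationary near $K^{j-1}$ and near $S_{s_{j+1}}$, and whose moving part avoids $a(S_{s_{j+1}})$. As $2j+1<n$, in general position it is a smooth isotopy of the open $j$-cells in the complement of $G(K^{j-1})$. Extending it to an isotopy of $V$ which fixes $G(K^{j-1})\cup a(S_{s_{j+1}})$, we obtain $(*_{j+1})$. Thus $(*_k)$ holds.

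\emph{Step III. Crossings of disjoint $k$-cells.} Take $G$ as in $(*_k)$ and $w$ as in Step~I, and let
\[
M=V\setminus G(K^{k-1}\cup S)\,,\qquad N=X\setminus(K^{k-1}\cup S)\,.
\]
The set $M$ is simply connected, because $G(K^{k-1})$ has codimension at least $4$, and $G$ and $w$ embed $N$ properly in $M$. Choose an admissible homotopy $W$ from $G$ to $w$, stationary near $K^{k-1}$. Since $(k+1)+(k-1)<n$, we can assume that it keeps $N$ in $M$. Call $c(\sigma,\tau)$ its crossing numbers.

The linear homotopy from $w$ to $u$ is admissible and consists of almost embeddings, if $w$ is close enough to $u$. Moreover, for disjoint $k$-cells, $c(\sigma,\tau)$ is, up to a universal sign, the degree of the Gauss map on $\partial(\sigma\times\tau\times[0,1])$. Hence $c$, restricted to disjoint pairs, represents $\pm o(G)=0$. It is therefore an integer combination of coboundaries of the elementary equivariant cochains associated with the cells $\sigma\times\rho$. Here $\sigma$ and $\rho$ are disjoint cells not contained in $S$, of dimensions $k$ and $k-1$.

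Each of these coboundaries is realized by a finger move. Namely, on a small ball of $\mathring\sigma\times(0,1)$ we take the connected sum of $W$, along a thin tube, with a small $(k+1)$-sphere linking $G(\mathring\rho)$. Since $W$ is stationary near $\rho$, this changes $c(\sigma,\tau)$, for $\tau\neq\sigma$, by the incidence number of $\tau$ and $\rho$, with an overall sign that we can choose. No other crossing number of distinct cells changes. After finitely many moves, $c$ vanishes on all disjoint pairs.

\emph{Step IV. Crossings of adjacent $k$-cells.} Let $\sigma\neq\tau$ be $k$-cells, not contained in $S$, with a common vertex $v$. We cancel $c(\sigma,\tau)$ by an arbitrarily small change of $w$ in $W^{1,p}$. For small $\lambda>0$, take a ball $B\subset\mathring\sigma$ with centre $x$ and radius comparable to $\lambda$, and a point $y\in\mathring\tau$, both within distance $\lambda$ of $v$. Join $w(x)$ to a tiny $k$-sphere linking $w(\tau)$ at $w(y)$, by an arc of length $O(\lambda)$ which otherwise avoids $w(X)$. To get the arc, follow the images of the segments $[x,v]$ and $[v,y]$ and use general position. If $v$ lies in a core $q$, make a small detour around $w(v)$; this is possible because $w(v)$ is on the relative boundary of the convex polytope $a(q)$.

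Now precompose $w$ on $B$ with a radial map collapsing $\frac12B$ to $x$. Then redefine it on $\frac12B$, so that $\frac12B\setminus\frac14B$ runs along the arc and $\frac14B$ wraps around the tiny sphere with a prescribed degree. The Lipschitz constant stays bounded as $\lambda\to0$, so the change in $W^{1,p}(\sigma)$ is $O(\lambda^{k/p})$. We smooth the new map and make it an embedding by general position. We prolong $W$ by growing this finger along the arc and across the small ball bounded by the sphere. This changes $c(\sigma,\tau)$ by any integer we wish, and does not affect the other pairs of distinct cells.

Once all adjacent pairs have been treated, Lemma~\ref{whitney} gives a compactly supported diffeomorphism of $M$ which carries $G|_N$ to $w|_N$. Composing $G$ with it concludes the proof.
\end{proof}

\section{Approximation of Sobolev homeomorphisms\label{approx}}

We now construct from $f$ a complex and a map $u$ to which Proposition~\ref{main} applies, and we estimate the energy away from $X$.

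\begin{proof}[Proof of Theorem~A]
Up to a reflection, $f$ is sense-preserving. Set $V=\Delta$ in case~(i) and $V=\R^n$ in case~(ii). By Theorem~\ref{ks} or by assumption, $f$ is a locally uniform limit of smooth embeddings $\Omega\to V$, which are onto $\Delta$ in case~(i). The last sentence of~(ii) was explained after Theorem~\ref{ks}.

Let $P\subset\Omega$ be a finite union of closed dyadic cubes, whose interior is connected and contains a given compact set. We are going to approximate $f$ in $W^{1,p}$ on an arbitrarily small translate of $P$. The approximating maps have the form $\Psi\circ G_0\circ\Phi$, where $G_0$ is one of the above embeddings, and $\Psi$ and $\Phi$ are diffeomorphisms of $V$ and of $\Omega$. This will prove~(i) and~(ii).

\smallskip
\emph{Step I. A piecewise constant gradient.} We fix, in this order, an integer $m\geq6$, a small $\eps_1>0$, a number $\kappa\in(0,1)$, and a small $\eps_2<\eps_1/2$. The number $\kappa$ is chosen so that $\int_{P\setminus E}|Df|^p<\eps_1/2$, where $E$ is the set on which all nonzero singular values of $Df$ lie in $[\kappa,1/\kappa]$.

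Call a matrix \emph{allowed} if its determinant is nonnegative, its nonzero singular values lie in $[\kappa,1/\kappa]$, and its kernel is spanned by some of the vectors of a rational orthonormal basis. Rational matrices are dense in $O(n)$. So, by Theorem~\ref{sign}, at almost every point of $E$ the matrix $Df$ is a limit of allowed ones. Divide $P$ into small equal dyadic cubes $P_i$. Let $A_i$ be an allowed matrix with $\fint_{P_i}|Df-A_i|^p<\eps_2/|P|$ if there is one, and $A_i=0$ otherwise. By the Lebesgue differentiation theorem, if the cubes are small enough then
\begin{equation}\label{pc}
\sum_i\int_{P_i}|Df-A_i|^p<\eps_1\,,\qquad\sum_{A_i\neq0}\int_{P_i}|Df-A_i|^p<\eps_2\,.
\end{equation}
These inequalities persist if all the cubes are translated by a vector $\xi$ in a small ball $B_0$ around the origin. We write $A$ for the function equal to $A_i$ on $P_i$, and $r_i$ for the rank of $A_i$. On $P_i$ we use rational orthonormal coordinates $(x,z)\in\R^{r_i}\times\R^{n-r_i}$, with $z$ along the kernel of $A_i$.

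Two mesh sizes $d\gg h$ remain to be chosen. Constants $C_{m,\kappa}$ depend only on $n,p,m,\kappa$, while constants $C_*$ may depend on everything fixed so far, but not on $d$ or $h$. We write $o(1)$ for quantities which, for fixed $d$, are made arbitrarily small by the choice of $h$ and then of the errors $\eta$ in Proposition~\ref{main} and Lemma~\ref{radial}.

\smallskip
\emph{Step II. The complex.} Let $1/d$ be a large integer, and associate with $P_i$ the hyperplanes $x_l\in d\,\Z$ and $z_l\in md\,\Z$. Cut each relatively open face of the cubes $P_i$, of any dimension up to $n$, by the hyperplanes of all the cubes which contain it. This makes $P$ a cell complex, whose cells we call \emph{coarse}. After a dilation by $1/d$ all the hyperplanes involved, including those bounding the $P_i$, belong to one periodic arrangement, by rationality. So the coarse cells, together with their boundary subdivisions, have finitely many shapes, independent of $d$.

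The $n$-cells contained in the interior of some $P_i$ are boxes with sides $d$ and $md$, and we call them \emph{inner boxes}. The other $n$-cells are \emph{border cells}; their total volume is at most $C_*d$. A \emph{sheet} is an $r_i$-dimensional face of an inner box of $P_i$ on which $z$ is constant. Let $F$ be the union of the sheets of dimension larger than $k$. We subdivide $F$ into \emph{fine} cubes of side $h$, with $d/(mh)$ an integer, and we let $K$ be the $k$-skeleton of the refined complex.

A coarse cell is \emph{basic} if it has dimension at most $k$ or lies in $F$. For a coarse $n$-cell $Q\subseteq P_i$ we set
\[
e(Q)=\sum_\sigma\fint_{K\cap\sigma}|Df-A_i|^p\quad\hbox{or}\quad e(Q)=\sum_\sigma\fint_{K\cap\sigma}\big(1+|Df|^p\big)\,,
\]
according as $Q$ is an inner box or a border cell. The sums run over the basic cells $\sigma\subseteq Q$, and the means refer to the Hausdorff measure of dimension $\min\{k,\dim\sigma\}$.

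Translate the whole configuration by $\xi\in B_0$. For almost every $\xi$ and every $h$, the map $f$ is of class $W^{1,p}$ on the cells of $K$, and its tangential derivative is the restriction of $Df$. The function $\varphi_i(y)=\fint_{B_0}|Df(y+\xi)-A_i|^p\,d\xi$ is continuous. Whatever $h$ is, the mean of $e(Q)$ over $\xi$ is at most $3^n\max_Q\varphi_i$ for an inner box, and at most $C_*$ for a border cell. Thus, by~\eqref{pc}, for small $d$ the inequalities
\begin{equation}\label{sums}
\sum_{\rm inner}|Q|e(Q)\leq C\eps_1\,,\quad\sum_{{\rm inner},\,A_i\neq0}|Q|e(Q)\leq C\eps_2\,,\quad\sum_{\rm border}|Q|e(Q)\leq C_*d
\end{equation}
hold in the mean over $\xi$. Apply Fatou's lemma to the sum of the three ratios between the left and the right sides. We find one $\xi$ for which~\eqref{sums} holds, with larger constants, along a sequence $h\to0$. We fix this translation, without changing notation, and take $h$ in this sequence.

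\smallskip
\emph{Step III. The choice of the cores.} Let $\sigma\subseteq F$ be a sheet of an inner box $Q\subset P_i$, and let $r=r_i$. Let $\omega$ be the function on $\sigma$ which equals $(\fint_{K\cap c}|Df-A_i|^p)^{1/p}$ on each fine $r$-cube $c$, so that $\fint_\sigma\omega^p\leq Ce(Q)$. The set $K\cap c$ is a connected union of $k$-cubes, so by Morrey's inequality the oscillation of $y\mapsto f(y)-A_iy$ on it is at most $Ch\omega$. The multilinear interpolation $v$ of this map at the fine vertices then satisfies $|Dv|\leq C\omega$. Therefore
\[
|v(y)-v(y')|\leq C|y-y'|\big(\mathcal M\omega(y)+\mathcal M\omega(y')\big)\qquad\hbox{on }\sigma\,,
\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator in $\R^r$ and $\omega$ is extended by zero.

Call $c$ \emph{regular} if $\mathcal M\omega\leq c_0\kappa/m$ at some interior point of $c$. For a suitable small $c_0=c_0(n,p)$ we get
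\begin{equation}\label{reg}
\big|f(y)-f(y')-A_i(y-y')\big|\leq\frac{\kappa}{100\,nm}\big(|y-y'|+h\big)
\end{equation}
whenever $y,y'\in K$ lie in regular cubes of $\sigma$. By the maximal inequality there are at most $C_{m,\kappa}e(Q)(d/h)^r$ irregular cubes. Let $I$ be the part of $K$ which they contain. By Lemma~\ref{cover}, $f(I)$ is covered by at most $C_{m,\kappa}e(Q)(d/h)^r$ sets of diameter at most $h$.

Group the fine cubes of $\sigma$ into \emph{blocks} of side $mh$. For a block $b$ made of regular cubes, pick a vertex $y_b$ and set $a_b(y)=f(y_b)+A_i(y-y_b)$. By~\eqref{reg},
\begin{equation}\label{close}
|f-a_b|\leq\kappa h/100\qquad\hbox{on }K\cap b\,.
\end{equation}
Let $Z$ be the union of all the basic cells, with $\mathring\sigma$ removed. It is compact and independent of $h$. We say that $b$ is \emph{good} if it is made of regular cubes and
\begin{equation}\label{good}
{\rm dist}\big(a_b(b),f(I)\big)>h\,,\qquad{\rm dist}\big(a_b(b),f(Z)\big)>\sqrt h\,.
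\end{equation}
In particular, good blocks lie in $\mathring\sigma$. If two sets $a_b(b)$ and $a_{b'}(b')$ come within distance $h$ of the same set of diameter $h$, then $|y_b-y_{b'}|\leq Cmh/\kappa^2$ by~\eqref{reg}. So the first condition in~\eqref{good} excludes a fraction at most $C_{m,\kappa}e(Q)$ of the blocks. The second excludes a fraction $o(1)$: since $f$ is injective and continuous, the image of any compact subset of $\mathring\sigma$ has positive distance from $f(Z)$.

In each good block, let $q^+$ and $q$ be obtained by removing one and two outer layers of fine cubes. Doing so in all the sheets of $F$, we get cores as in Section~\ref{top}, and the corresponding sets $S$ and $X$. The fraction $\theta(\sigma)$ of $\sigma$ which is not covered by cores satisfies
\begin{equation}\label{theta}
\theta(\sigma)\leq C/m+C_{m,\kappa}\,e(Q)+o(1)\,.
\end{equation}

\smallskip
\emph{Step IV. The map $u$.} In a good block $b$, let $\psi:b\to[0,1]$ be a $1/h$-Lipschitz function equal to $1$ on $q^+$ and to $0$ on $\partial b$. For $0\leq t\leq1$ put $u_t=f+t\psi(a_b-f)$ on $K\cap b$, and put $u_t=f$ on the part of $K$ outside the good blocks. Define $u=u_1$ on $K$, and $u=a_b$ on the core of $b$. Then $|u-f|=o(1)$ on $X$, so $u(X)\subset V$. By~\eqref{close}, on the $k$-cells $c$ of a good block we have
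\begin{equation}\label{du}
|D_cu|\leq C|A_i|+|Df-A_i|\,.
\end{equation}

We claim that a point $y$ of a good block $b\subset\sigma$ can have the same image as another point $y'$, under $u_t$ or under $u$, only if $y'\in\mathring\sigma$ and $|y-y'|<h$. If $y'\notin\mathring\sigma$, its image is within $Ch/\kappa$ of $f(Z)$, and the second condition in~\eqref{good} applies for small $h$. If $y'\in\mathring\sigma$ lies in no regular cube, its image is in $f(I)$, and the first condition applies. Otherwise we use~\eqref{reg} and~\eqref{close}, comparing a point of a core with a vertex of its fine cube. If $|y-y'|\geq h$, they show that the difference of the images is within $\kappa|y-y'|/2$ of $A_i(y-y')$. Since $|A_i(y-y')|\geq\kappa|y-y'|$, the claim follows.

Disjoint fine cells of $\sigma$ have distance at least $h$, and $f$ is injective. So every $u_t$ is an almost embedding of $K$. As $u$ is injective on $X\cap q^+$, the claim also gives $u(X\setminus q)\cap u(q)=\emptyset$. The restriction of $a_b$ to $\sigma$ extends to an affine map of $\R^n$ with positive determinant: this is clear if $r_i<n$, and if $r_i=n$ then $\det A_i>0$. Thus assumption~(a) of Proposition~\ref{main} holds.

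Now choose $G_0$ so close to $f$ on $P$ that it preserves orientation, and that the linear homotopy from $G_0|_K$ to $f|_K$ consists of almost embeddings. Following this homotopy by $u_t$ gives assumption~(b).

\smallskip
\emph{Step V. Filling the cells.} We apply Proposition~\ref{main}. Then we apply Lemma~\ref{radial} to all the cells of the refined complex which are not in $X$, in order of increasing dimension. Each time we take the support disjoint from $S$ and from all other cells of the same or lower dimension. On faces of inner boxes we use the lemma in the coordinates $(x,z/m)$, in which they are cubes. Let $G$ be the resulting embedding. It equals $u$ on $S$, and it is arbitrarily close to $u$ on the cells of $K$.

By induction on the dimension and by~\eqref{du}, on every fine cell $c\subset P_i$ of dimension at least $k$ we have
\[
\fint_c|D_cG|^p\leq C|A_i|^p+C\fint_{K\cap c}|Df-A_i|^p+o(1)\,.
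\]
On the cores, $D_xG$ equals $A_i$, which we identify with its restriction to the $x$ directions. Consequently, for every sheet $\sigma$ of an inner box $Q\subset P_i$,
\begin{equation}\label{sheet}
\fint_\sigma|D_xG-A_i|^p\leq C\theta(\sigma)|A_i|^p+Ce(Q)+o(1)\,.
\end{equation}
For sheets of dimension at most $k$ this holds with $\theta(\sigma)=0$, because $u=f$ on them.

Next, for every face $\sigma$ of $Q$, including $Q$ itself,
\begin{equation}\label{face}
\fint_\sigma\big(|D_xG|+m|D_zG|\big)^p\leq C|A_i|^p+Cm^pe(Q)+o(1)\,,
\end{equation}
where only the derivatives tangential to $\sigma$ are taken. For the faces in $F$ this follows by averaging over the fine cells, as they have no tangential $z$ direction. For the other basic faces it holds because $u=f$ on them and $A_i$ vanishes in the $z$ directions. For the remaining faces it follows by induction from Lemma~\ref{radial}. The same induction, together with the finiteness of the set of shapes, gives for the border cells
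\begin{equation}\label{border}
\fint_Q|DG|^p\leq C_*e(Q)\,.
\end{equation}

\smallskip
\emph{Step VI. Compressing the kernel.} We now send most of each inner box onto its sheets. Let $t:P_i\to[0,1-1/m]$ be a smooth function, chosen independently of $d$ up to the translation, with compact support in the interior of $P_i$, and equal to $1-1/m$ on the concentric cube of ratio $1-1/m$. An inner box is \emph{central} if $t\equiv1-1/m$ on it. For small $d$ the support of $t$ is covered by inner boxes, and the non-central ones have total volume at most $C|P_i|/m$.

On an inner box, written as $[0,d]^{r_i}\times[0,L]^{n-r_i}$ with $L=md$, set $\chi(x,z)=(x,z')$, where $z_l'$ is the truncation to $[0,L]$ of
\begin{equation}\label{chi}
\frac L2+\frac{z_l-L/2}{1-t(x,z)}\,.
\end{equation}
Extended by the identity, $\chi$ is a Lipschitz map which preserves every box. The rows of $D\chi$ corresponding to truncated coordinates vanish. The other rows are, up to an error $C_*d$, those of a diagonal matrix with entries in $[1,m]$. So for small $d$ the matrix $D\chi$ lies in the convex set of weakly diagonally dominant matrices with nonnegative diagonal.

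Let $\chi_s$ be $s\,{\rm Id}$ plus $1-s$ times the mollification of $\chi$ at scale $s$ by an even kernel. Its differential is strictly diagonally dominant, and so is the mean of the differential along any segment. Hence, for small $s>0$, $\chi_s$ is a diffeomorphism supported in $P$. By dominated convergence $G\circ\chi_s\to G\circ\chi$ in $W^{1,p}(P)$ as $s\to0$. The maps $G\circ\chi_s$ have the required form, so it only remains to show that $g=G\circ\chi$ is close to $f$.

Split an inner box $Q$ into at most $3^n$ pieces $R$, according to whether each $z_l'$ equals $0$, equals $L$, or is \emph{free}, that is, strictly in between. Then $\chi$ maps $R$ into a face $\sigma$ of $Q$, spanned by the $x$ directions and the free ones. Fix the values of the non-free variables. By~\eqref{chi} and diagonal dominance, $\chi$ is injective in the other variables, with Jacobian at least $1/2$. The Jacobian is at least $m$ if $Q$ is central and some coordinate is free. Thus, for every function $\varphi\geq0$,
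\[
\int_R\varphi\circ\chi\leq\nu\,|Q|\fint_\sigma\varphi\,,
\]
with $\nu=2$ in general and $\nu=1/m$ in the latter case.

If no coordinate is free, then $\sigma$ is a sheet and $Dg=(D_xG\circ\chi,0)$ almost everywhere on $R$, so we use~\eqref{sheet}. Otherwise $|Dg|\leq C(|D_xG|+m|D_zG|)\circ\chi$ on $R$, with tangential derivatives only, so we use~\eqref{face}. In this second case the term $|A_i|^p$ gains a factor $C/m$, either from $\nu$ or from the total volume of the non-central boxes. Adding up, and recalling~\eqref{sums}, \eqref{theta} and~\eqref{border}, we obtain
\begin{equation}\label{final}
\int_P|Dg-A|^p\leq\frac Cm\int_P|A|^p+Cm^p\eps_1+C_{m,\kappa}\,\eps_2+C_*d+o(1)\,.
\end{equation}

\smallskip
\emph{Step VII. Conclusion.} By~\eqref{pc}, $\int_P|A|^p$ is bounded independently of the parameters. These are chosen in the order $m,\eps_1,\kappa,\eps_2,d,h,\eta$. So~\eqref{final} and~\eqref{pc} make $\|Dg-Df\|_{L^p(P)}$ as small as we wish.

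By~\eqref{sums} and~\eqref{theta} we can also assume that $\chi^{-1}(X)$ fills at least half of $P$. On this set
\[
|g-f|\leq|G-u|\circ\chi+|u-f|\circ\chi+|f\circ\chi-f|
\]
is uniformly small, because $\chi$ moves points by at most $Cmd$. The Poincar\'e inequality on $P$ then shows that $\|g-f\|_{L^p(P)}$ is small too. This proves~(i) and~(ii).

Finally, let $\Omega$ be bounded and Lipschitz, and let $f\in W^{1,p}(\Omega)$. The flow $\Theta_t$ of a smooth, compactly supported vector field which points uniformly inwards along $\partial\Omega$ satisfies $\Theta_t(\overline\Omega)\subset\Omega$ for small $t>0$. Moreover $f\circ\Theta_t\to f$ in $W^{1,p}(\Omega)$ as $t\to0$. Approximating $f$ on $\Theta_t(\overline\Omega)$ and composing with $\Theta_t$, we get the smooth embeddings in~(iii). Each of them is bi-Lipschitz on a compact neighbourhood of $\overline\Omega$. So its affine interpolations on fine regular triangulations, which converge to it in $W^{1,\infty}$, are eventually injective near $\overline\Omega$. This completes the proof.
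\end{proof}

\end{document}
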